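# The Complexity of Planar Counting Problems with Constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the planar counting constraint satisfaction problems with constants. The domain may be any finite set, and the constraints may have any arities and any nonnegative rational weights. Such a problem is solvable in polynomial time if its constraints satisfy a condition that we call *planar balance*, and is #P-hard otherwise. The tractable class includes problems whose nonplanar versions are #P-hard and even NP-hard to satisfy. Assuming #P ⊄ FP, we also show that no algorithm decides on which side of the dichotomy a given problem lies.

**Key words.** planar, constraint satisfaction, #P-hard, dichotomy, undecidability

## 1. Introduction

Hunt, Marathe, Radhakrishnan and Stearns [HMRS98] proved that a list of particular counting problems, including #3Sat and #1-Ex3MonoSat, remain #P-hard on planar instances. Later work has replaced such lists by classifications. Without planarity, counting constraint satisfaction with nonnegative weights is classified over every finite domain [Bu13, DR13, CCL16]. With planarity, the Boolean domain is classified [GW12, CF17]. So is the case of one symmetric nonnegative binary constraint over any domain, by Liu and Meng [LM26]; see also [CMY26, CT26].

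To our knowledge, no classification of planar counting has allowed both an arbitrary domain and arbitrary arities. We give one, for all languages in which variables can be set to constants. Our results are the following.

1. **The dichotomy (Theorem 5.3).** Let $\mathcal F$ be a finite set of nonnegative rational functions on a finite domain, containing the constants. Suppose that in the matrix of every planar gadget over $\mathcal F$, any two columns are proportional or have disjoint supports. Then #Pl-CSP($\mathcal F$) is in FP. Otherwise it is #P-hard.

2. **New tractable problems (Corollary 6.4).** There is a set of relations with constants whose counting problem is #P-hard in general but in FP on planar instances. Its algorithm uses no matchgates.

3. **Undecidability (Corollary 6.5).** Assuming #P ⊄ FP, the boundary in result 1 is undecidable. The corresponding nonplanar boundary is decidable [DR13, CCL16].

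One corollary concerns the question of [VV86], recalled in [HMRS98], whether NP-completeness implies #P-completeness. Assuming P ≠ NP, it does for every planar constraint satisfaction problem with constants, with respect to Turing reductions.

| Constraints | Domain | Result for planar instances | Reference |
|---|---|---|---|
| Particular problems | Fixed | #P-hardness | [HMRS98] |
| Any arity, complex weights | Boolean | Dichotomy | [CF17] |
| One symmetric binary function, nonnegative weights | Any | Dichotomy | [LM26] |
| Any arity, nonnegative weights, with constants | Any | Dichotomy | * |

**Table 1.** The star marks the result of this paper.

The dichotomies of [CF17, LM26] do not assume constants, so ours does not contain them. Our hardness reductions are Turing reductions, whereas those of [HMRS98] are parsimonious or weakly parsimonious. Some such loss is necessary unless P = NP, since many of our hard problems have an easy decision version.

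The main difficulty is the algorithm. The nonplanar algorithms [BD06, DR13, CCL16] rely on a Mal'tsev polymorphism, and the language of result 2 has none. We instead derive, from planar gadgets alone, enough structure on variables that lie far apart in the plane.

Several ingredients come from earlier work.

- Planar balance is the planar form of the weak balance of Cai, Chen and Lu [CCL16], which descends from [BG05, DR13]. Theorem 5.2 adapts their vector representation.
- Claim 1 in Lemma 4.1 adapts a standard local-to-global argument for Mal'tsev terms; see [FV09].
- Passing to simple quotients and learning their linear structure by recursive calls is an idea from Zhuk's algorithm [Zh20].
- Section 6 uses the solution groups and pictures of Slofstra [Sl20]. Their link with planarity appears in [Ar12, MR20]. Cai, Maran and Young [CMY26] proved that it is undecidable whether planar gadgets can separate two domain elements. Result 3 concerns tractability itself.

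Section 2 gives the definitions, and §3 proves hardness. Section 4 develops the structure of planar balanced instances, and §5 gives the algorithms. Section 6 proves results 2 and 3, and §7 lists open problems.

## 2. Definitions and preliminaries

**Definition 2.1.** A *language* $\mathcal F$ on a finite domain $D$ is a finite set of functions $D^r\to\mathbb Q_{\ge0}$, of any arities $r\geq1$. Relations are identified with 0–1 functions. The language *has constants* if it contains the unary relation $\{a\}$ for every $a\in D$.

An *instance* $G$ consists of variables and constraints $f(x_1,\dots,x_r)$ with $f\in\mathcal F$. The weight $F(w)$ of an assignment $w$ is the product of the values of the constraints. We call $w$ a *solution* if $F(w)>0$.

As in [HMRS98], $G$ is *planar* if the bipartite graph joining each constraint to its variables is planar. No cyclic order of the arguments is prescribed. The problem #Pl-CSP($\mathcal F$) is to compute $Z(G)=\sum_w F(w)$ for planar $G$.

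We also allow equality constraints. Identifying the two variables of such a constraint removes it and preserves planarity and $Z$. Equality lets us duplicate a variable, so variables named separately below may be assumed distinct. To *pin* a variable is to impose a constant on it.

**Definition 2.2.** A *gadget* is a planar instance with distinguished variables, its *terminals*, that lie on a common face of some drawing. Its *function* is obtained by summing $F$ over all other variables. A relation is *definable* if it is the support of the function of a gadget.

A definable set can be imposed on any variable without losing planarity. A definable binary relation can be imposed on two variables that share a face. We draw its gadget beside an arc joining them, so that they still share a face. Hence definable binary relations are closed under composition, converse and intersection.

**Definition 2.3.** The *matrix* of a gadget with terminals $z_1,\dots,z_k,x$ is its function, with rows indexed by the values of $\bar z=(z_1,\dots,z_k)$ and columns by the values of $x$. The language $\mathcal F$ is *planar balanced* if, in every such matrix, any two columns are proportional or have disjoint supports.

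In such a matrix, two rows that are both positive in some column are proportional.

**Lemma 2.4.** If $M$ is the matrix of a gadget, then $M^{\mathsf T}M$ is the function of a gadget with two terminals.

*Proof.* Draw the gadget in a half-plane with $x,z_1,\dots,z_k$ on the boundary line, in this order after renumbering. Glue it to its mirror image at $z_1,\dots,z_k$. The two copies of $x$ lie on the outer face. ∎

We use two known hardness results.

**Theorem 2.5** [HMRS98, Va01]. Counting the independent sets of a planar graph is #P-hard. Pl-1-Ex3MonoSat asks for an assignment making exactly one variable true in each clause of a planar formula with three unnegated variables per clause. It is NP-complete, and its counting version is #P-complete.

## 3. Hard planar counting problems

For a function $g$, let $g^-$ equal $1/g$ on the support of $g$ and $0$ elsewhere. Let $g^{\max}$ be the set on which $g$ attains its maximum. The next lemma is the usual interpolation argument.

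**Lemma 3.1.** Let $g\in\mathcal F$ be unary or binary and not identically zero. Let $g'$ be $g^-$ or $g^{\max}$. Then #Pl-CSP($\mathcal F\cup\{g'\}$) is Turing reducible to #Pl-CSP($\mathcal F$).

*Proof.* Suppose $g'$ occurs $m$ times. Replace each occurrence by $k$ parallel copies of $g$. The new instance is planar and has value $\sum_\lambda c_\lambda\lambda^k$. Here $\lambda$ ranges over the polynomially many products of $m$ nonzero values of $g$, and $c_\lambda$ does not depend on $k$.

Taking $k=1,2,\dots$ gives a Vandermonde system for the $c_\lambda$. The required value is $\sum_\lambda c_\lambda/\lambda$ for $g^-$, and $c_\lambda$ with $\lambda=(\max g)^m$ for $g^{\max}$. ∎

**Theorem 3.2.** If $\mathcal F$ has constants and is not planar balanced, then #Pl-CSP($\mathcal F$) is #P-hard.

*Proof.* We add finitely many unary and binary functions to $\mathcal F$, each by a gadget or by Lemma 3.1. Let $M$ violate planar balance, and put $P=M^{\mathsf T}M$. We obtain
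$$C(x,y)=\frac{P(x,y)^2}{P(x,x)P(y,y)},$$
with value $0$ if either column is zero.

By the Cauchy–Schwarz inequality, $C\le1$, with equality exactly for proportional nonzero columns. Moreover, $C$ depends only on the proportionality classes $[x]$ and $[y]$. Some value of $C$ lies strictly between $0$ and $1$. Let $\mu=C(a,b)$ be the largest such value.

Pinning gives the unary function $C(x,a)C(x,b)$. It equals $\mu$ on $U=[a]\cup[b]$ and is at most $\mu^2$ elsewhere. So we obtain the set $U$. Next consider
$$g(x,y)=1_U(x)\,1_U(y)\,C^-(x,y)\,C(x,a)\,C(y,a).$$
This is $\mu^2$ on $[b]\times[b]$ and $1$ on the rest of $U\times U$. Thus $g^{\max}$ is the relation on $U$ saying that $x$ and $y$ do not both lie in $[b]$.

Given a planar graph with $n$ vertices, put $g^{\max}$ on every edge. On every vertex put $U$ and $j$ copies of $C(\cdot,a)$. The value of this instance is
$$\sum_s i_s\,|[a]|^{\,n-s}\,|[b]|^{\,s}\,\mu^{js},$$
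where $i_s$ is the number of independent sets of size $s$. The values for $j=0,\dots,n$ determine every $i_s$. Now apply Theorem 2.5. ∎

## 4. The structure of planar balanced instances

Throughout this section, $\mathcal F$ has constants and is planar balanced. Every instance is planar and comes with a drawing.

### 4.1. Overview of the proofs

Planar balance speaks only about variables on one face. We first extend its main consequence to any two variables. We then pass to smallest nontrivial quotients of the variables. We show that these behave like the unknowns of a linear system, wherever they lie in the plane.

We say that values *occur* if some solution takes them. The *relation between* some variables is the set of tuples that occur on them. A binary relation is *rectangular* if it contains $(a',b')$ whenever it contains $(a,b)$, $(a,b')$ and $(a',b)$. Planar balance gives:

**(R)** If $\bar z$ and $x$ lie on one face, then the relation between $\bar z$ and $x$ is rectangular.

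A *route* from $x$ to $y$ is a simple arc that meets the drawing only in variables. Its *length* is the number of variables in its interior. The faces on the two sides of an edge share the variable of that edge, so any two variables are joined by a route. Two operations shorten a route with an interior variable $p$.

**Pinning.** If $p$ is pinned, replace it by two pinned copies, one for the edges on each side of the route. This shortens the route and does not change the relation between the other variables.

**Moving.** Given a definable binary relation $Q$, add a new variable $w$ and the constraint $Q(p,w)$. Draw the gadget along the route, on either the $x$ side or the $y$ side of $p$. Then $w$ has a shorter route to that end.

### 4.2. Pairs of variables

**Lemma 4.1.** In every instance, the relation between any two variables $x,y$ is rectangular.

*Proof.* We use induction on the length $d$ of a route from $x$ to $y$. The case $d=0$ is (R). Let $d>0$, and let $p$ be the last interior variable, so that $p$ and $y$ share a face. Let $R$ be the relation between $x,p,y$. The following two claims hold for every instance with such a route.

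**Claim 1.** If $(a,c,b)$, $(a',c,b)$ and $(a,c_1,b_1)$ are in $R$, then so is $(a',c_1,b_1)$.

The relation $\{(c',b'):(a,c',b')\in R\}$ is definable, by pinning $x$. Impose it on $(p,y)$. In the new instance, the relation between $x$ and $p$ is rectangular by induction. It contains $(a,c)$, $(a',c)$ and $(a,c_1)$, and hence $(a',c_1)$. So for some $b_2$, both $(a',c_1,b_2)$ and $(a,c_1,b_2)$ are in $R$.

Now pin $p$ to $c_1$ in the original instance. By induction, the relation between $x$ and $y$ becomes rectangular. It contains $(a,b_2)$, $(a',b_2)$ and $(a,b_1)$, and hence $(a',b_1)$. This proves the claim.

**Claim 2.** Suppose two values $b_0,b_1$ of $y$ occur with a common value of $p$, and also with a common value of $x$. Then they occur with the same values of $x$.

Let $X$ be the definable set of values of $x$ that occur with $b_1$. There is a triple $(a_0,c_0,b_0)\in R$ with $a_0\in X$. Take any $(a,c,b_0)\in R$. By (R), $b_0$ and $b_1$ occur with the same values of $p$. In particular, $c_0$ and $c$ both occur with $b_1$.

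Restrict $x$ to $X$. The pairs $(c_0,b_0)$, $(c_0,b_1)$ and $(c,b_1)$ still occur on $(p,y)$. By (R), so does $(c,b_0)$. Thus $(a',c,b_0)\in R$ for some $a'\in X$. Choose $c_1$ with $(a',c_1,b_1)\in R$. Claim 1 gives $(a,c_1,b_1)\in R$, so $a\in X$. The claim follows by symmetry.

To finish, suppose that $(a_0,b_0)$, $(a_0,b_1)$ and $(a_1,b_0)$ occur on $(x,y)$. Restrict $y$ to the definable set of values that occur with $a_0$. The three pairs still occur, and we work in this restricted instance.

Let $Q$ be the relation between $p$ and $y$. By moving, add a variable $w$ with $Q(p,w)$ and a shorter route to $x$. The same three pairs occur on $(x,w)$, so by induction $(a_1,b_1)$ does too. Hence there are $c$ and $b_2$ with $(a_1,c,b_2)\in R$ and $(c,b_1)\in Q$.

The values $b_1$ and $b_2$ both occur with $p=c$, and both occur with $x=a_0$. By Claim 2, $(a_1,b_1)$ occurs on $(x,y)$. ∎

### 4.3. Simple variables

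A *congruence* is a definable equivalence relation $\theta$ on a nonempty set $A\subseteq D$. The set $A$ and the classes of $\theta$ are then definable. We call $\theta$ *maximal* if $\theta\ne A\times A$ and no congruence lies strictly between $\theta$ and $A\times A$. Equality is a congruence on every nonempty definable set. So every definable set with at least two elements has a maximal congruence.

Let $\theta$ be maximal, and put $S=A/\theta$. Subsets and bijections of such quotients are called definable if their preimages are. A subset $T\subseteq S$ is *nontrivial* if $1<|T|<|S|$.

**Definition 4.2.** A *simple variable* is a pair $t=(x,\theta)$, where $\theta$ is a maximal congruence on a set $A$ containing all values of $x$ that occur. Its value is the class of $x$ in $S$. We use three terms.

- $t$ is *full* if every element of $S$ occurs.
- $t$ is *determined by* $\bar z$ if each occurring value of $\bar z$ occurs with only one value of $t$.
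- $t$ is *independent of* $\bar z$ if each occurring value of $\bar z$ occurs with every element of $S$.

In any face at $x$ we may add a new variable $\hat x$ with the constraint $\theta(x,\hat x)$. It ranges over the whole class of $x$, so it represents $t$ by an ordinary variable. To pin $t$ is to restrict $x$ to one class.

**Lemma 4.3.** Let $t=(x,\theta)$ be full, and let $\bar z$ and $x$ lie on one face. Then $t$ is determined by $\bar z$ or independent of $\bar z$.

*Proof.* Call two values of $\hat x$ related if they occur with a common value of $\bar z$. This relation is definable by Lemma 2.4. By (R), it is an equivalence relation on $A$. It contains $\theta$, so it is $\theta$ or $A\times A$. These are the two stated cases. ∎

**Lemma 4.4.** In Lemma 4.3, suppose that $t$ is determined by $\bar z$ and that $S$ has a nontrivial definable subset $T$. Then $t$ is determined by a single variable of $\bar z$.

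*Proof.* Replace $\bar z$ by a minimal subtuple that determines $t$. Suppose it contains two variables $p,q$, and pin its other variables to their values in some solution. By minimality and Lemma 4.3, $t$ is now independent of $p$ and independent of $q$. It is still determined by $(p,q)$.

Fix an occurring value $c$ of $p$. Let $U$ be the relation between $\hat x$ and $q$ when $p$ is pinned to $c$. Let $Q$ be the relation between $p$ and $q$ when $t$ is restricted to $T$. Define $E(a,a')$ to mean
$$\exists\, b,b',c':\quad U(a,b)\wedge Q(c',b)\wedge Q(c',b')\wedge U(a',b').$$

This is a composition of definable relations, so it is definable. It is symmetric, and it is rectangular by (R). It contains $\theta$, because every $a\in A$ has some $b$ with $U(a,b)$, and every such $b$ has some $c'$ with $Q(c',b)$. A reflexive, symmetric, rectangular relation is an equivalence. So $E$ is a congruence on $A$.

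Taking $c'=c$ shows that all elements of $\bigcup T$ are related by $E$. Conversely, let $a\in\bigcup T$ and $E(a,a')$, with witnesses as above. Then $Q(c,b)$ holds, and rectangularity of $Q$ gives $Q(c,b')$. Since $(p,q)$ determines $t$, we get $a'\in\bigcup T$.

Thus $\bigcup T$ is a class of $E$. This contradicts the maximality of $\theta$. ∎

**Lemma 4.5.** Let $t=(x,\theta)$ be full, and let $y$ be any variable or simple variable. Then $t$ is determined by $y$ or independent of $y$.

*Proof.* We may assume that $y$ is an ordinary variable. For each occurring value of $y$, consider the set of values of $t$ that occur with it. These sets are definable and cover $S$. By Lemma 4.1 applied to $\hat x$ and $y$, any two are equal or disjoint. So the lemma holds if $S$ has no nontrivial definable subset.

Otherwise we use induction on the length of a route from $x$ to $y$. Restrict $x$ to $A$. Split each interior variable of the route into two unpinned copies, one for each side. In the resulting instance $G'$, the variables $x$, $y$ and all the copies lie on one face. The solutions of the original instance are the solutions of $G'$ in which the two copies of each variable agree. In particular, $t$ is full in $G'$.

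Let $\bar z$ consist of $y$ and all the copies. If $t$ is independent of $\bar z$ in $G'$, then it is independent of $y$ in the original instance. If not, Lemmas 4.3 and 4.4 give a single variable $z$ of $\bar z$ that determines $t$ in $G'$. If $z=y$, we are done.

So let $z$ be a copy of an interior variable $p$. Let $Q$ be the definable relation between $z$ and $\hat x$ in $G'$. By moving, add to the original instance a variable $w$ with $Q(p,w)$ and a shorter route to $y$. Every solution extends to $w$, and $(w,\theta)$ always has the same value as $t$. Apply the induction hypothesis to $(w,\theta)$. ∎

### 4.4. Independent sets of simple variables

A set $B$ of simple variables is *independent* if every assignment to $B$ occurs. A *circuit* is a minimal set of full simple variables that is not independent. In a satisfiable instance, a circuit has at least two members.

**Lemma 4.6.** Let $B$ be independent, and let $y$ be a variable or simple variable. Choose $B'\subseteq B$ maximal such that every occurring value of $y$ occurs with every assignment to $B'$. Then $(B',y)$ determines every member of $B\setminus B'$. Consequently $|B\setminus B'|\le|D|$.

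*Proof.* Fix $t\in B\setminus B'$. Let $G_s$ be the instance with $B'$ pinned to $s$. In every $G_s$, the variable $t$ is full, and $y$ takes the same set $Y$ of values. By Lemma 4.5, $t$ is determined by $y$ or independent of $y$ in $G_s$. By the maximality of $B'$, it is determined for at least one $s$.

Suppose both cases arise. Then there are $s,s'$ differing at just one $u\in B'$, with $t$ independent of $y$ in $G_s$ and determined by $y$ in $G_{s'}$. Pin $B'\setminus\{u\}$ as in $s$, and pin $t$ to any value. Then $u$ is full, since $B$ is independent.

The value $s(u)$ occurs with every element of $Y$. The value $s'(u)$ occurs with a nonempty proper subset of $Y$. So $u$ is neither determined by $y$ nor independent of $y$, contrary to Lemma 4.5.

Finally, in any $G_s$ the value of $y$ determines $B\setminus B'$, which takes at least $2^{|B\setminus B'|}$ values. ∎

**Corollary 4.7.**

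(1) Suppose $B$ is independent and the instance stays satisfiable when $r$ variables are pinned. Then some $B'\subseteq B$ with $|B\setminus B'|\le r|D|$ is independent in the pinned instance.

(2) In a satisfiable instance, each member of a circuit $C$ is determined by the others.

*Proof.* For (1), apply Lemma 4.6 once for each pin. For (2), take distinct $t,y\in C$. Apply Lemma 4.6 with $B=C\setminus\{y\}$ and $B'=C\setminus\{t,y\}$. ∎

**Lemma 4.8.** If two full simple variables $t=(x,\theta)$ and $t'=(x',\theta')$ determine each other, then the bijection between their values is definable.

*Proof.* We use induction on the length of a route from $x$ to $x'$. For length $0$, take $\hat x$ and $\hat x'$ as terminals. Otherwise let $p$ be the first interior variable, and apply Lemma 4.3.

If $t$ is independent of $p$, pin $p$ to an occurring value. Then $t$ stays full, so the bijection is unchanged. If $p$ determines $t$, use the relation between $p$ and $\hat x$ to move $t$ past $p$, as in Lemma 4.5. In both cases the route becomes shorter. ∎

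Fix an element $0$ in each quotient $S$. For an assignment $\tau$ to a set $B$ and for $u\in B$, let $\tau_u$ agree with $\tau$ at $u$ and be $0$ elsewhere.

**Theorem 4.9.** Each quotient $S=A/\theta$ has an abelian group structure, with identity $0$ and depending only on $\theta$, for which the following holds. Let $B$ be a maximal independent subset of a set of full simple variables in a satisfiable instance. Then each member $t$ of that set is a function $f$ of $B$, and
$$f(\tau)=f(0)+\sum_{u\in B}\bigl(f(\tau_u)-f(0)\bigr).\tag{1}$$

*Proof.* If $t\notin B$, then $B\cup\{t\}$ contains a circuit through $t$. By Corollary 4.7(2), $t$ is a function of the other members of that circuit. If $t\in B$ or the circuit has two members, then $f$ depends on one argument, and (1) holds in any group. So if $S$ is never the value set of a member of a larger circuit, any group structure will do.

Otherwise consider a circuit with $t=f(u_1,\dots,u_r)\in S$ and $r\ge2$. A *section* of $f$ is obtained by fixing all arguments but one. Every section is a bijection by Corollary 4.7(2), and is definable by Lemma 4.8. Put $q=|S|$.

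**Step 1.** *The set $S$ has no nontrivial definable subset.* Suppose $T$ is one. Pin $u_3,\dots,u_r$ and restrict $t$ to $T$. Then $u_1$ is full, and each value of $u_2$ occurs with exactly $|T|$ of the $q$ values of $u_1$. This contradicts Lemma 4.5.

**Step 2.** *Construction of the group.* Let $H$ be the group of definable permutations of $S$. The set of fixed points of an element of $H$ is definable, by equating the two terminals. By Step 1, a nonidentity element has at most one fixed point. Let $K$ consist of the identity and the elements without fixed points. This set depends only on $\theta$.

Put $\varphi_\gamma=f(\cdot,\gamma,0,\dots,0)$. For a fixed $\delta$, the $q$ permutations $\varphi_\gamma\varphi_\delta^{-1}$ lie in $K$, and they send any given point to $q$ different points. So $H$ is transitive. Its $q$ point stabilizers have order $|H|/q$ and meet pairwise in the identity. Hence $|K|=|H|-q(|H|/q-1)=q$.

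It follows that $K=\{\varphi_\gamma\varphi_\delta^{-1}\}_\gamma$ for each $\delta$. So $K$ is closed under $(\kappa,\kappa')\mapsto\kappa'\kappa^{-1}$, and is a group acting regularly on $S$. Identify $\kappa\in K$ with $\kappa(0)\in S$. The action is then left multiplication.

**Step 3.** *Proof of (1).* Let $f$ now come from any circuit with at least three members in which $t$ has value set $S$. Consider two sections in the argument $u_i$. If their fixed arguments differ in exactly one place, they disagree everywhere, so they differ by an element of $K$. Since $K$ is a group, any two sections in $u_i$ differ by an element of $K$.

Write $g(\tau)=f(\tau)f(0)^{-1}$, and let $\tau'$ be $\tau$ with $u_i$ set to $0$. Comparing the section through $\tau$ with the section through $0$ gives
$$g(\tau)=g(\tau')\,g(\tau_{u_i}).$$
Apply this for $i=1$ and $i=2$ to assignments supported on $u_1,u_2$. It shows that $g(\tau_{u_1})$ and $g(\tau_{u_2})$ commute. They range independently over $K$, so $K$ is abelian. Repeated use of the identity gives (1). ∎

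## 5. Polynomial time planar counting problems

**Theorem 5.1.** If $\mathcal F$ has constants and is planar balanced, then in polynomial time one can find a solution of a planar instance or report that there is none.

*Proof.* It suffices to decide satisfiability, since a solution can then be found by pinning variables one at a time. The algorithm has a finite table built in. The table contains a maximal congruence for each definable set with at least two elements, and the group structure of Theorem 4.9 on its quotient.

We allow each variable $x$ to carry a nonempty definable list $A_x$ of permitted values, initially $D$. We use induction on $h=\max_x|A_x|$. The case $h=1$ is trivial.

For each $x$ with $|A_x|\ge2$, let $t_x$ be the simple variable given by the table. A *point* is an assignment to all the $t_x$. Whether a point occurs in an instance can be decided by one recursive call. Indeed, replacing these lists by the chosen classes makes every list smaller than $h$.

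Let $G_j$ consist of the lists and the first $j$ constraints. We maintain the following invariant.

- All the $t_x$ are full in $G_j$.
- We know a maximal independent subset $B$ of the $t_x$.
- We know the points of $G_j$ in which at most one member of $B$ is nonzero.

By (1), these data let us compute the point of $G_j$ that extends any assignment to $B$. For $G_0$, take $B$ to be the set of all the $t_x$.

Let $k$ be the largest arity of a constraint, and put $c=(k+1)|D|$. We pass from $G_j$ to $G_{j+1}$ in three steps.

**Step 1.** List the points of $G_j$ in which at most $c+1$ members of $B$ are nonzero. There are polynomially many. By recursive calls, find the set $W$ of those that occur in $G_{j+1}$.

Suppose $t_x=\gamma$ in some solution of $G_{j+1}$. In $G_j$, pin $x$ and the variables of the new constraint to their values in that solution. Every solution of the pinned instance is a solution of $G_{j+1}$ with $t_x=\gamma$. By Corollary 4.7(1), some $B'\subseteq B$ with $|B\setminus B'|\le c$ is independent in the pinned instance. Setting $B'$ to $0$ gives a point of $W$ with $t_x=\gamma$.

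Thus $W$ exhibits every value that each $t_x$ takes in $G_{j+1}$. If $W$ is empty, report that there is no solution.

**Step 2.** Suppose some $t_x$ is not full in $G_{j+1}$. Replace $A_x$ by the union of the classes that occur, and restart from $G_0$. The new list is strictly smaller, and no solution is lost. It is definable, by the gadget $G_{j+1}$ with terminal $\hat x$.

**Step 3.** Otherwise all the $t_x$ are full in $G_{j+1}$. Let $B'\subseteq B$ with $|B\setminus B'|\le c$. We claim that $B'$ is independent in $G_{j+1}$ if and only if every assignment to $B'$ with at most one nonzero entry appears in $W$.

If $B'$ is independent, each such assignment extends to a point of $G_{j+1}$. That point has at most $c+1$ nonzero entries on $B$, so it lies in $W$. If $B'$ is not independent, it contains a circuit. By Corollary 4.7(2), the zero assignment and an assignment that is nonzero only at one member of this circuit cannot both occur. This proves the claim.

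By the argument of Step 1, some such $B'$ is independent. Test all of the polynomially many candidates, and take a largest independent one. It is a maximal independent subset of $B$, so it determines $B$ by Theorem 4.9. It therefore determines every $t_x$, and is a maximal independent subset of all the $t_x$. The points required by the invariant are in $W$.

If all constraints are added, the instance is satisfiable. With $n$ variables there are at most $n|D|$ restarts. So we make polynomially many recursive calls, each on an instance no larger than the input. The depth of the recursion is at most $|D|$, so the running time is polynomial. ∎

**Theorem 5.2.** If $\mathcal F$ has constants and is planar balanced, then #Pl-CSP($\mathcal F$) is in FP.

*Proof.* By Theorem 5.1, we may assume that the instance has a solution. Since routes exist, we can order the variables $x_1,\dots,x_n$ so that each one after the first shares a face with an earlier one. Let $M_i(u,a)$ be the total weight of the assignments with $(x_1,\dots,x_{i-1})=u$ and $x_i=a$.

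Split each of $x_1,\dots,x_{i-1}$ into new terminals, one for each incident edge. All the faces at these variables merge into one face, on which $x_i$ also lies. Each row of $M_i$ is a row of the matrix of this gadget. By planar balance, two rows of $M_i$ that are positive in a common column are proportional. So for each occurring value $a$ of $x_i$, the number
$$s_i(a)=\frac{M_i(u,a)}{\sum_b M_i(u,b)}$$
is the same for all $u$ with $M_i(u,a)>0$. For a solution $w$, telescoping gives
$$M_i(w_1,\dots,w_i)=\frac{F(w)}{\prod_{j>i}s_j(w_j)},\qquad Z=\frac{F(w)}{\prod_{j\geq1} s_j(w_j)}.\tag{2}$$

We compute $s_n,s_{n-1},\dots,s_1$ in this order. To get $s_i(a)$, find a solution with $x_i=a$, and let $u$ be its first $i-1$ values. For each $b$, look for a solution that begins with $(u,b)$. If there is none, then $M_i(u,b)=0$. Otherwise (2) gives $M_i(u,b)$.

All these searches use Theorem 5.1 with pins. Each $s_i(a)$ is a ratio of two sums of weights, so it has polynomial length. Finally, (2) gives $Z$. ∎

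Theorems 3.2 and 5.2 together give the main result.

**Theorem 5.3.** Let $\mathcal F$ be a language with constants on any finite domain. Then #Pl-CSP($\mathcal F$) is in FP if $\mathcal F$ is planar balanced, and is #P-hard under polynomial time Turing reductions otherwise.

**Corollary 5.4.** Assume P ≠ NP, and let $\mathcal F$ be a finite set of relations with constants. If satisfiability of planar instances over $\mathcal F$ is NP-complete, then #Pl-CSP($\mathcal F$) is #P-complete under Turing reductions.

*Proof.* By Theorem 5.1, $\mathcal F$ is not planar balanced. Apply Theorem 3.2. ∎

## 6. New tractable problems and undecidability

Let $\Sigma$ be a finite system of equations over $\mathbb Z_2$, with set of unknowns $V$. Equation $e$ reads $\sum_{v\in V_e}z_v=b_e$, where $V_e\neq\emptyset$.

The *solution group* of $\Sigma$ has generators $J$ and $x_v$ for $v\in V$. Its relations say that every generator has square $1$ and that $J$ is central. They also say, for each $e$, that the $x_v$ with $v\in V_e$ commute and have product $J^{b_e}$.

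**Theorem 6.1** (Slofstra [Sl20, Corollary 3.3], with [CLS17]). It is undecidable, given $\Sigma$, whether $J=1$ in its solution group.

A *planar copy* of $\Sigma$ is a linear system with a planar bipartite graph, in which each unknown has a type in $V$. Each of its equations must be a copy of some equation $e$, using one unknown of each type in $V_e$. The next lemma is a form of van Kampen's lemma, as used in [Sl20]. We include the proof.

**Lemma 6.2.** $J=1$ if and only if some planar copy of $\Sigma$ has no solution.

*Proof.* Suppose a planar copy has no solution. Then some set of its equations uses each unknown an even number of times, and has right sides with odd sum. Keep only these equations, and pair consecutive edges around each unknown. This gives a plane graph whose vertices are equations and whose edges are labelled by types. Take a component whose right sides have odd sum.

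Around each vertex, the product of the generators on the edges is $J^{b_e}$. Contracting an edge between distinct vertices preserves this property, with the exponents added. We end with one vertex, with exponent $1$ and noncrossing loops. The word around it cancels completely, so $J=1$.

Conversely, let $\Phi$ be the free product of the groups $\langle x_v\rangle$ of order two. The solution group is the quotient of $\Phi\times\langle J\rangle$ by the relators $wJ^{b_e}$, where $w$ is the product of the $x_v$, $v\in V_e$, in any order. If $J=1$, we therefore have an identity $\prod_i g_iw_ig_i^{-1}=1$ in $\Phi$ whose corresponding right sides have odd sum.

Write this word along a line. Below the line, join the letters that cancel, by noncrossing arcs. Above the line, join the letters of each $w_i$ to a new vertex. Also join corresponding letters of $g_i$ and $g_i^{-1}$ by nested arcs. Discard closed curves, and regard the remaining curves as unknowns. This is a planar copy whose equations add up to $0=1$. ∎

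We now define a language $\mathcal F_\Sigma$ on the domain
$$\{0,1\}\ \cup\ \bigl(V\times\{0,1\}^3\times\mathbb Z_2\bigr).$$
For $\beta\in\{0,1\}^3$, put $\varepsilon(\beta)=0$ if exactly one bit of $\beta$ is $1$, and $\varepsilon(\beta)=1$ otherwise. The language consists of the constants and the following relations.

- For each $e$, the relation $R_e$ of all tuples $\bigl((v,\beta,z_v)\bigr)_{v\in V_e}$ with a common $\beta$ and $\sum_{v\in V_e} z_v=\varepsilon(\beta)\,b_e$.
- For each $v\in V$ and $i\in\{1,2,3\}$, the relation $P_{v,i}$ of all pairs $\bigl((v,\beta,z),\beta_i\bigr)$.

**Theorem 6.3.**

(1) If $J\ne1$, then #Pl-CSP($\mathcal F_\Sigma$) is in FP.

(2) If $J=1$, then planar satisfiability over $\mathcal F_\Sigma$ is NP-complete, and #Pl-CSP($\mathcal F_\Sigma$) is #P-complete.

(3) If $\Sigma$ has no solution, the hardness statements in (2) hold for instances that need not be planar.

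*Proof.* (1) Remove the equality constraints. Variables occurring in no $R_e$ or $P_{v,i}$ contribute an easily computed factor. Every other variable is forced to be a bit or to have a definite type $v$. If these requirements conflict, the answer is $0$.

Group the typed variables into the components formed by the constraints $R_e$. All variables of a component carry the same $\beta$. If a component contains a pinned variable, its $\beta$ is known. We then count the choices of its $z$-coordinates by Gaussian elimination.

If a component has no pinned variable, its $z$-coordinates satisfy a planar copy of $\Sigma$ or the homogeneous version of that copy, according to $\beta$. Both systems are solvable, by Lemma 6.2. So they have the same number of solutions, and this number does not depend on $\beta$.

It remains to count the choices of the bit variables and of the three bits of each component. These are subject only to equalities and constants, so they are easily counted.

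(2) Take a connected planar copy without a solution, and turn its equations into constraints $R_e$. Choose one of its variables $w$, of type $v$. Add the constraints $P_{v,i}(w,y_i)$ for $i=1,2,3$.

This is a gadget with terminals $y_1,y_2,y_3$. Its value is a fixed power of $2$ if exactly one terminal is $1$ and the others are $0$. Otherwise its value is $0$. Substituting it for the clauses gives a weakly parsimonious reduction from Pl-1-Ex3MonoSat. Apply Theorem 2.5.

(3) Use a connected component of $\Sigma$ without a solution in place of the planar copy. ∎

**Corollary 6.4.** There is a finite set of relations with constants, on a domain of size 146, with the following properties. In general its satisfiability problem is NP-complete and its counting problem is #P-complete. On planar instances both are solvable in polynomial time.

*Proof.* Let $\Sigma$ be the magic square. Its nine unknowns form a $3\times3$ array in which the rows and the first two columns sum to $0$, and the last column sums to $1$. It has no solution. The matrices of Mermin and Peres [Me90, Pe90] represent its solution group with $J\mapsto-I$, so $J\ne1$. Apply Theorem 6.3. ∎

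This language expresses the exactly-one relation by a nonplanar instance, so it has no Mal'tsev polymorphism.

**Corollary 6.5.** Assume #P ⊄ FP. Then no algorithm decides, given a finite set $\mathcal F$ of relations with constants, whether #Pl-CSP($\mathcal F$) is in FP. Equivalently, no algorithm decides whether $\mathcal F$ is planar balanced.

*Proof.* The language $\mathcal F_\Sigma$ is computable from $\Sigma$. By Theorem 6.3, its planar counting problem is in FP exactly when $J\ne1$. Apply Theorems 6.1 and 5.3. ∎

## 7. Conclusions and open problems

In the presence of constants, one unbalanced planar gadget makes planar counting #P-hard, and the absence of such a gadget gives a polynomial time algorithm. This holds over every finite domain. Corollary 6.5 shows that, unless #P ⊆ FP, the condition cannot be replaced by a decidable one. The following questions remain.

1. Is there a dichotomy for arbitrary languages without constants? It would have to include the Ising cases of [LM26] as well as the problems of §6.
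2. Does the dichotomy extend to negative or complex weights? Our proofs use nonnegativity both in §3 and in passing from functions to their supports.
3. What happens if the cyclic order of the arguments of each constraint is prescribed, as in [CF17]? Lemma 2.4 needs mirror images.
4. Can the exponent in Theorem 5.1 be made independent of $|D|$?
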